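# Isolated left orders and the first ℓ²-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group with positive first $\ell^2$-Betti number has no isolated left order. In particular, no one-relator group with at least three generators has one, which answers a question of Alonso and Brum. The same holds for all groups of deficiency at least two and all non-abelian limit groups. We also prove that a left-orderable group with positive first $\ell^2$-Betti number has no locally rigid action on the line and, if it is finitely generated, no coarsely connected positive cone. The main tool is that the real Hilbert space $\ell^2(G;\mathbb R)$ of any left-orderable group $G$ carries a $G$-invariant total order.

## 1. Introduction

All groups in the statements below are countable. A *positive cone* of $G$ is a subsemigroup $P$ with $G=P\sqcup\{1\}\sqcup P^{-1}$. Positive cones correspond to left-invariant total orders by the rule $x<y\iff x^{-1}y\in P$. They form a compact, metrizable, totally disconnected space $\mathcal{LO}(G)$ [Si]. A cone $P$ is *isolated* in this space exactly when some finite subset of $P$ lies in no other positive cone. If $G$ is left-orderable and has no isolated order, then $\mathcal{LO}(G)$ is a Cantor set.

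### Previous results

A central problem of the subject is to decide which groups have isolated orders (see [ABR, AB]). Braid groups have them [DD]. So do torus knot groups and various amalgams [De, It], and so does $F_n\times\mathbb Z$ for even $n$ [MMRT].

Their absence has been proved one family at a time:

- for non-abelian free groups, by McCleary and by Navas [Mc, Na];
- for free products, by Rivas [Ri];
- for virtually solvable groups with infinitely many orders, by Rivas and Tessera [RT];
- for the amalgams $F_n*_{\mathbb Z}F_m$ with $n\ge2$, which include closed hyperbolic surface groups, by Alonso, Brum and Rivas [ABR]. They also showed that these groups have no locally rigid action on the line.

Alonso and Brum [AB] added three families, each with $n\ge2$: the amalgams $F_n*_{\mathbb Z}H$, the cyclic HNN extensions of $F_n$, and the groups $\langle t,x_1,\dots,x_n\mid tw_1\cdots tw_k\rangle$ with $w_i\in\langle x_1,\dots,x_n\rangle$ and $k\le3$. They conjectured that the last result holds for all $k$, and asked:

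> Can a one-relator group generated by three or more elements have an isolated order? [AB, Question 1]

For non-abelian limit groups, Alonso, Antolín, Brum and Rivas [AABR] proved that no positive cone is coarsely connected. This rules out finitely generated cones, which form a special class of isolated orders.

### New results

We give an obstruction that does not depend on a presentation or a splitting. Write $b_1^{(2)}(G)$ for the first $\ell^2$-Betti number.

**Theorem A.** *If $b_1^{(2)}(G)>0$, then $G$ has no isolated left order.*

**Corollary 1.1.** *The space $\mathcal{LO}(G)$ is a Cantor set if $G$ is any of the following:*

1. *a torsion-free group $\langle x_1,\dots,x_n\mid r\rangle$ with $n\ge3$;*
2. *a left-orderable group with a presentation with $n$ generators and at most $n-2$ relators;*
3. *a non-abelian limit group;*
4. *the fundamental group of a compact, connected, orientable, irreducible $3$-manifold with a boundary component of genus at least $2$;*
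5. *a left-orderable amalgam $A*_CB$ or HNN extension $A*_C$, with $C$ amenable and $b_1^{(2)}(A)>0$;*
6. *a left-orderable group that is measure equivalent (for example, commensurable) to one of the above.*

A group with torsion has no left order, so item 1 answers the question of Alonso and Brum and proves their conjecture. Torus knot groups show that the numerical bounds in items 1 and 2 are sharp. Theorem A contains all the non-existence results for isolated orders listed above, except the one for virtually solvable groups. Its converse fails, as $\mathbb Z^2$ shows.

Next, consider the actions $G\to\mathrm{Homeo}_+(\mathbb R)$ without global fixed points, with the topology of locally uniform convergence of each group element. Following [ABR], two such actions are *semi-conjugate* if there is a non-decreasing map $k:\mathbb R\to\mathbb R$, unbounded above and below, with $k\rho_1(g)=\rho_2(g)k$ for all $g$. This is an equivalence relation [ABR, §2.1]. An action is *locally rigid* if its semi-conjugacy class contains a neighbourhood of it.

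**Theorem B.** *Let $G$ be left-orderable with $b_1^{(2)}(G)>0$, and let $\rho$ be an action of $G$ on the line without global fixed points. Every neighbourhood of $\rho$ contains two actions without global fixed points that are conjugate by an orientation-reversing homeomorphism. Consequently, $\rho$ is not locally rigid.*

The following consequence needs no orderability hypothesis.

**Corollary 1.2.** *A group with a presentation with $n$ generators and at most $n-2$ relators has no locally rigid action on the line.*

A subset of a finitely generated group is *coarsely connected* if some bounded neighbourhood of it in the Cayley graph is connected.

**Theorem C.** *If $G$ is finitely generated and $b_1^{(2)}(G)>0$, then no positive cone of $G$ is coarsely connected.*

Cones described by regular languages are coarsely connected [AABR], so these groups have no regular positive cone. Theorem C therefore extends both the result of [AABR] on limit groups and that of Hermiller and Šunić [HS] on free products.

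Theorems A and B rest on the next result. A *$G$-module* will mean a left $\mathbb RG$-module. An *invariant order* on a $G$-module is a total order that makes it an ordered real vector space and is preserved by $G$.

**Theorem D.** *A group $G$ is left-orderable if and only if $\ell^2(G;\mathbb R)$ has an invariant order.*

The usual rule, which takes the sign of the leading coefficient, does not prove this: the support of an $\ell^2$ function need not have a least or a greatest element.

### Method and sources

The hypothesis $b_1^{(2)}(G)>0$ gives a cocycle, and hence an affine action of $G$ on the algebra $\mathcal U(G)$ of affiliated operators. Starting from a given left order, we order $\mathcal U(G)$ so that this action permutes a family of intervals. Comparing the intervals by their left ends, or by their right ends, gives two different left orders close to the given one.

Several ingredients come from elsewhere. Proposition 2.2 is a matrix form of a special case of Linnell's theorem [Li]. We prove it by a wandering subspace argument of the kind used for Hardy spaces and subdiagonal algebras [Ar], and claim no novelty for it. The induction in Section 3 is modelled on that of Burns and Hale [BH]. The normalization of cocycles in Lemma 4.1 is from Peterson and Thom [PT]. The actions we build resemble the laminar actions of [BMRT]. Theorem C is an analogue for orders of the $\ell^2$ obstruction to a non-empty Bieri–Neumann–Strebel invariant (see [HK]).

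Let $\mathcal N(G)$ be the group von Neumann algebra. There are inclusions of $G$-modules $\mathcal N(G)\subseteq\ell^2(G)\subseteq\mathcal U(G)$. We use two standard facts.

- **(U1)** $\mathcal U(G)$ is the Ore localization of $\mathcal N(G)$ at its non-zero-divisors [Lü, Theorem 8.22].
- **(U2)** $b_1^{(2)}(G)=\dim_{\mathcal N(G)}H^1(G,\mathcal U(G))$ [PT, Theorem 2.2].

We do not assume the Atiyah conjecture.

## 2. A Nakayama lemma for positive cones

Let $P$ be a positive cone of $G$, with order $<$. Write $\mathbb RP$ for the linear span of $P$ in $\mathbb RG$. It is closed under multiplication.

**Definition 2.1.** A linear subspace $W$ of a $G$-module $V$ is *$P$-closed* if $PW\subseteq W$ and, for all $n\ge1$, $B\in M_n(\mathbb RP)$ and $u\in V^n$,
$$u-Bu\in W^n\ \Longrightarrow\ u\in W^n .$$
The module $V$ is *$P$-Nakayama* if $\{0\}$ is $P$-closed, that is, if $u=Bu$ always forces $u=0$. It is *Nakayama* if it is $P$-Nakayama for some positive cone $P$.

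We will often use two immediate facts about a $P$-closed subspace $W$. First, $xW$ is $xPx^{-1}$-closed for every $x\in G$. Second,
$$x\le y\ \Longrightarrow\ xW\supseteq yW. \tag{1}$$

**Proposition 2.2.** *The modules $\ell^2(G)$ and $\mathcal U(G)$ are $P$-Nakayama for every positive cone $P$.*

*Proof.* Let $A=1-B$ with $B\in M_n(\mathbb RP)$. Let $L\subseteq\ell^2(G)^n$ be the closed complex span of the left translates of the rows $A_1,\dots,A_n$ of $A$. We first show that $L=\ell^2(G)^n$. Put
$$L_0=L\cap\ell^2(P\cup\{1\})^n,\qquad L_+=L\cap\ell^2(P)^n .$$
Taking the coefficient of $1\in G$ defines a linear map $L_0\to\mathbb C^n$ with kernel $L_+$. It is onto, because it sends the rows of $A$ to the standard basis. Hence the orthogonal complement $D$ of $L_+$ in $L_0$ has dimension $n$. Let $d_1,\dots,d_n$ be an orthonormal basis of $D$.

For $p\in P$ we have $pD\subseteq L_+$, so $pD\perp D$. It follows that $yD\perp xD$ whenever $x<y$. Thus the vectors $xd_j$, for $x\in G$ and $1\le j\le n$, form an orthonormal family in $L$.

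Let $e_1,\dots,e_n$ be the standard generators of $\ell^2(G)^n$, and let $\pi$ be the orthogonal projection onto $L$. By Bessel's inequality and Parseval's identity,
$$\sum_i\|\pi e_i\|^2\ \ge\ \sum_{i,j,x}|\langle e_i,xd_j\rangle|^2=\sum_j\sum_{i,x}|\langle x^{-1}e_i,d_j\rangle|^2=\sum_j\|d_j\|^2=n .$$
So every $e_i$ lies in $L$. As $L$ is closed and $G$-invariant, $L=\ell^2(G)^n$.

Now let $u\in\ell^2(G)^n$ satisfy $Au=0$, and define $u^*$ by $u_j^*(g)=\overline{u_j(g^{-1})}$. Then $\langle xA_i,u^*\rangle=(Au)_i(x^{-1})=0$ for all $x$ and $i$. So $u^*\perp L$, and $u=0$.

Finally, let $u\in\mathcal U(G)^n$ satisfy $Au=0$. By (U1) there is an invertible $b\in\mathcal U(G)$ with $ub\in\mathcal N(G)^n\subseteq\ell^2(G)^n$. Then $A(ub)=0$, so $ub=0$ and $u=0$. ∎

The next lemma is our substitute for leading terms.

**Lemma 2.3.** *Let $V$ be $P$-Nakayama, and let $E\subseteq V$ be a finite set containing a non-zero vector. There are $P$-closed subspaces $M\subseteq\Lambda$ such that*
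$$E\subseteq\Lambda,\qquad P\Lambda\subseteq M,\qquad E\not\subseteq M .$$

*Proof.* Let $N\subseteq V$ be a subspace with $PN\subseteq N$. Call $u\in V^n$ an *$N$-system* if
$$u=Bu+\nu\qquad\text{for some }B\in M_n(\mathbb RP),\ \nu\in N^n .$$
Let $\overline N$ be the set of all coordinates of all $N$-systems. It contains $N$, as one sees by taking $B=0$. We claim that $\overline N$ is a $P$-closed subspace.

A concatenation of $N$-systems is an $N$-system. So any finite subset of $\overline N$ occurs among the coordinates of a single system $u=Bu+\nu$. If $a$ is a row with entries in $\mathbb R+\mathbb RP$, then $au=(aB)u+a\nu$, so $(u,au)$ is again an $N$-system. Thus $\overline N$ is a subspace and $P\overline N\subseteq\overline N$.

Suppose that $v-Cv\in\overline N^{\,m}$ with $C\in M_m(\mathbb RP)$. Write $v-Cv=Tu$, where $T$ is a real matrix and $u=Bu+\nu$ is an $N$-system. Then $v=Cv+TBu+T\nu$, so $(u,v)$ is an $N$-system and $v\in\overline N^{\,m}$. This proves the claim.

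Let $N_+$ be the span of $PE$, and let $N_0$ be the span of $E\cup PE$. Put $M=\overline{N_+}$ and $\Lambda=\overline{N_0}$. Clearly $M\subseteq\Lambda$ and $E\subseteq\Lambda$.

If $u=Bu+\nu$ is an $N_0$-system, then $Bu=B(Bu)+B\nu$ is an $N_+$-system, so $Bu\in M^n$. Hence $pu=p(Bu)+p\nu\in M^n$ for all $p\in P$. This proves $P\Lambda\subseteq M$.

Suppose that $E\subseteq M$. Take an $N_+$-system $u=Bu+\nu$ that has every element of $E$ among its coordinates. By the definition of $N_+$, we can write $\nu=Cu$ with $C\in M_n(\mathbb RP)$. Then $u=(B+C)u$, so $u=0$. This contradicts the hypothesis on $E$. ∎

## 3. Ordering Nakayama modules

A subset of a totally ordered set is *convex* if it contains every point lying between two of its points.

**Theorem 3.1.** *Let $V$ be a $P$-Nakayama $G$-module and $W$ a $P$-closed subspace. Then $V$ has an invariant order in which $W$ is convex.*

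We begin by describing the filtration of $V$ defined by any $P$-closed subspace $W$. An *upper set* is a subset $I\subseteq G$, possibly empty, such that $x\in I$ and $x<y$ imply $y\in I$. Upper sets are totally ordered by inclusion and are permuted by left translation. For an upper set $I$ put
$$W_I=\{0\}\cup\bigcup_{x\in I}xW,\qquad H_I=\{g\in G: gI=I\}.$$
By (1), $W_I$ is a subspace. Since $gW_I=W_{gI}$, the quotient $V/W_I$ is an $H_I$-module.

For $v\in V$ put
$$I(v)=\{x\in G: v\notin xW\}.$$
This is an upper set, which we think of as the size of $v$. The definitions give
$$I(gv)=gI(v),\qquad I(v+v')\subseteq I(v)\cup I(v'), \tag{2}$$
$$v\ne0\ \Longrightarrow\ v\notin W_{I(v)},\qquad\quad I(v)\subsetneq I\ \Longrightarrow\ v\in W_I. \tag{3}$$

The key point is that the Nakayama property passes to these quotients, provided we allow the group and the cone to change.

**Lemma 3.2.** *For every upper set $I$, the $H_I$-module $V/W_I$ is Nakayama.*

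*Proof.* For $I=\emptyset$ this is the hypothesis on $V$. Otherwise the sets $\{x\in I:x\le y\}$, for $y\in I$, are non-empty and nested. Choose an ultrafilter $\omega$ on $I$ containing all of them, and put
$$Q=\bigl\{h\in H_I:\ \{x\in I: h\in xPx^{-1}\}\in\omega\bigr\}.$$
Each $xPx^{-1}$ is a positive cone of $G$, so $Q$ is a positive cone of $H_I$.

Let $B\in M_n(\mathbb RQ)$ and $u\in V^n$ satisfy $u-Bu\in W_I^n$. By (1) there is $y\in I$ with $u-Bu\in(yW)^n$. Only finitely many elements of $Q$ occur in $B$, so there is $x\in I$ with $x\le y$ such that all of them lie in $xPx^{-1}$. Now $u-Bu\in(xW)^n$, and $xW$ is $xPx^{-1}$-closed. Hence $u\in(xW)^n\subseteq W_I^n$. So $V/W_I$ is $Q$-Nakayama. ∎

Call a family $(v_i)$ of vectors in a $G$-module *pointed* if no non-empty finite sum $\sum_k\lambda_kg_kv_{i_k}$, with $\lambda_k>0$ and $g_k\in G$, is zero.

**Lemma 3.3.** *Let $v_1,\dots,v_m$ be non-zero vectors in a Nakayama $G$-module $V$. There are signs $\varepsilon_i\in\{\pm1\}$ such that $(\varepsilon_iv_i)$ is pointed.*

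*Proof.* We use induction on $m$, for all groups and modules at once. The case $m=0$ is trivial.

Let $m\ge1$ and let $V$ be $P$-Nakayama. Apply Lemma 2.3 to $E=\{v_1,\dots,v_m\}$, and use the filtration defined by $W=M$. We may assume that $v_1\notin M$.

For $x\ge1$ we have $v_1\notin xM$, by (1). For $x<1$ we have $x^{-1}v_1\in P\Lambda\subseteq M$. So $I(v_1)$ equals $I_0=\{x:x\ge1\}$. Since $I_0$ has a least element, $H_{I_0}$ is trivial.

Replacing a vector $v_i$ by a $G$-translate does not affect the statement. By (2), and leaving $v_1$ unchanged, we may therefore assume that $I(v_i)=I(v_j)$ whenever these two sets lie in the same $G$-orbit.

For each set $I$ among the $I(v_i)$, consider the images in $V/W_I$ of the vectors $v_i$ with $I(v_i)=I$. They are non-zero by (3). We choose their signs so that they form a pointed family in the $H_I$-module $V/W_I$, as follows.

- If $I=I_0$, the group $H_I$ is trivial. Take a linear functional that vanishes on none of these finitely many images, and choose the signs that make its values positive.
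- If $I\ne I_0$, there are fewer than $m$ such vectors. Use Lemma 3.2 and the induction hypothesis.

Suppose that a non-empty sum $\sum_k\lambda_kg_k\varepsilon_{i_k}v_{i_k}$ with all $\lambda_k>0$ vanishes. After multiplying by an element of $G$, we may assume that the largest of the sets $g_kI(v_{i_k})$ is $I=I(v_j)$ for some $j$. Reduce the sum modulo $W_I$. By (2) and (3), the terms with $g_kI(v_{i_k})\subsetneq I$ disappear.

Each remaining term satisfies $g_kI(v_{i_k})=I$. By our normalization, $I(v_{i_k})=I$, and so $g_k\in H_I$. At least one term remains. This contradicts the choice of signs for $I$. ∎

**Lemma 3.4.** *Every Nakayama module has an invariant order.*

*Proof.* By Lemma 3.3 and compactness of $\{\pm1\}^{V\setminus\{0\}}$, there are signs $\varepsilon(v)$ such that the whole family $(\varepsilon(v)v)_{v\ne0}$ is pointed. Let $C$ be the set of non-empty finite sums of vectors $\lambda g\,\varepsilon(v)v$ with $\lambda>0$, $g\in G$ and $v\neq 0$. Then $C$ is closed under addition, positive scalars and the action of $G$. It omits $0$, and it contains $v$ or $-v$ for each $v\ne0$. So $C$ is the set of positive vectors of an invariant order. ∎

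*Proof of Theorem 3.1.* Use the filtration defined by the given subspace $W$. Pick one upper set $I$ in each $G$-orbit. By Lemmas 3.2 and 3.4, we can choose an $H_I$-invariant order on $V/W_I$. Transport it to $V/W_{gI}$ by $g$. By $H_I$-invariance, the result depends only on the set $gI$.

Declare $v\neq0$ to be positive if its image in $V/W_{I(v)}$ is positive. By (3), exactly one of $v$ and $-v$ is positive. Positivity is preserved by $G$ and by positive scalars.

Suppose that $v$ is positive, that $I(v')\subseteq I:=I(v)$, and that the image of $v'$ in $V/W_I$ is non-negative. Then $v+v'$ has positive image in $V/W_I$. In particular $v+v'\notin W_I$, so $I(v+v')\supseteq I$. By (2), $I(v+v')=I$. Hence $v+v'$ is positive.

By (3), this observation applies to any two positive vectors, taken in a suitable order. So we have defined an invariant order.

The observation also applies when $v\notin W$ is positive and $v'=-w$ with $w\in W$. Indeed, in that case $1\in I(v)\setminus I(v')$, so $I(v')\subsetneq I(v)$. Thus every positive vector outside $W$ exceeds all of $W$, and $W$ is convex. ∎

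*Proof of Theorem D.* If $G$ is left-orderable, then $\ell^2(G;\mathbb R)\subseteq\ell^2(G)$ is Nakayama by Proposition 2.2, and Lemma 3.4 applies. Conversely, an invariant order restricts to a left order on the set of basis vectors $\delta_g$, $g\in G$. ∎

## 4. Cocycles and intervals

A *cocycle* is a map $c:G\to V$ with $c(gh)=c(g)+gc(h)$. It satisfies $c(g)=-gc(g^{-1})$, and it defines an affine action
$$g*v=gv+c(g).$$
This action preserves every invariant order on $V$.

**Lemma 4.1.** *Let $b_1^{(2)}(G)>0$, and let $t\in G$ have infinite order. There is a non-zero cocycle $c:G\to\mathcal U(G)$ with $c(t)=0$.*

*Proof.* By (U2) there is a cocycle $c_0$ that is not a coboundary. No non-zero $\ell^2$ function is invariant under left or right translation by $t$. So $t-1$ is a non-zero-divisor in $\mathcal N(G)$, and it is invertible in $\mathcal U(G)$ by (U1). Take
$$c(g)=c_0(g)-(g-1)(t-1)^{-1}c_0(t).\qquad∎$$

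For subsets $J,J'$ of an ordered set, $J<J'$ means that every element of $J$ is less than every element of $J'$.

**Proposition 4.2.** *Let $b_1^{(2)}(G)>0$, let $P$ be a positive cone of $G$ with order $<$, and let $S\subseteq G$ be finite. There are an invariant order on $V=\mathcal U(G)$, a convex subspace $\Lambda\subseteq V$ and a cocycle $c:G\to V$ such that:*

- *(a) $x\Lambda\supseteq y\Lambda$ whenever $x\le y$;*
- *(b) $c(S)\subseteq\Lambda$;*
- *(c) for every $y\in G$ there is $g\in G$ with $y\Lambda<g*(y\Lambda)$.*

*Proof.* The group $G$ is non-trivial and torsion-free. Fix $t\ne1$ and take $c$ from Lemma 4.1. Enlarge $S$ so that $c(S)$ contains a non-zero vector.

By Proposition 2.2, we can apply Lemma 2.3 to $E=c(S)$ and obtain $M\subseteq\Lambda$. By Theorem 3.1, $V$ has an invariant order in which $\Lambda$ is convex. Then (a) and (b) hold. Since $P\Lambda\subseteq M$ and $E\not\subseteq M$, we also have
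$$c(G)\not\subseteq\bigcap_{x\in G}x\Lambda . \tag{4}$$

Fix $y\in G$ and consider the convex sets
$$K_g=g*(y\Lambda)=c(g)+gy\Lambda\qquad(g\in G).$$
If two of them are disjoint, then $K_h<K_{h'}$ for some $h,h'$, and (c) holds with $g=h^{-1}h'$. So suppose that any two of them meet.

Let $g\in G$ and put $x=gy$. Choose $\tau\in\{t,t^{-1}\}$ with $\tau\in xPx^{-1}$. Then $\tau x\Lambda\subseteq x\Lambda$. Also $c(\tau)=0$, so $c(\tau g)=\tau c(g)$. Since $K_g$ meets $K_{\tau g}$,
$$c(g)-\tau c(g)\in x\Lambda .$$
As $x\Lambda$ is $xPx^{-1}$-closed, it follows that $c(g)\in x\Lambda$.

Thus $c(g)\in gy\Lambda$ for every $g\in G$. For all $s,g\in G$ we then get
$$c(s)=c(sg)-sc(g)\in sgy\Lambda .$$
For fixed $s$, the element $sgy$ ranges over all of $G$. This contradicts (4). ∎

For a non-empty convex set $J\subseteq V$, write
$$J^-=\{v\in V:v<J\},\qquad J^+=\{v\in V:v>J\}.$$
The sets $J^-$ are totally ordered by inclusion, and so are the sets $J^+$. Both $J^-$ and $J^+$ can only grow when $J$ shrinks.

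## 5. Proofs of Theorems A and C

*Proof of Theorem A.* Let $P$ be a positive cone with order $<$, and let $F\subseteq P$ be finite. We construct two distinct left orders in which every element of $F$ is positive.

Apply Proposition 4.2 with $S=F^{-1}$, and put $J_g=g*\Lambda=c(g)+g\Lambda$. For each $\sigma\in\{-,+\}$ define
$$g\prec_\sigma h\iff J_g^\sigma\subsetneq J_h^\sigma,\quad\text{or}\quad J_g^\sigma=J_h^\sigma\text{ and }g<h .$$
These are total orders on $G$, being lexicographic. They are left-invariant because $J_{kg}^\sigma=k*J_g^\sigma$.

Let $s\in F$. By (b), $c(s)=-sc(s^{-1})\in s\Lambda$. So $J_s=s\Lambda\subseteq\Lambda=J_1$, and hence $J_1^\sigma\subseteq J_s^\sigma$. Since also $1<s$, we get $1\prec_\sigma s$ for both signs $\sigma$.

By (c) with $y=1$, there is $g$ with $J_1<J_g$. Then $J_1^-\subsetneq J_g^-$ and $J_g^+\subsetneq J_1^+$. So $1\prec_-g$, while $g\prec_+1$. The two orders are distinct, and therefore $P$ is not isolated. ∎

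*Proof of Theorem C.* Suppose that $P$ is coarsely connected. Then there is a finite set $S\subseteq P$, generating $G$, such that any two elements of $P$ are joined by a sequence in $P$ with steps $x\mapsto xs^{\pm1}$, $s\in S$. Indeed, one can take for $S$ the positive elements of a large ball.

Fix $t\in S$ and take $c$ from Lemma 4.1. Put $N=\sum_{s\in S}\mathbb RP\,c(s)$. If $x\in P$ and $s\in S$, then
$$c(xs)-c(x)=xc(s)\in N .$$
So $c$ is constant on $P$ modulo $N$. Since $c(t)=0$, we get $c(s)\in N$ for every $s\in S$.

In other words, the vector $u=(c(s))_{s\in S}$ satisfies $u=Bu$ for some square matrix $B$ over $\mathbb RP$. By Proposition 2.2, $u=0$. As $S$ generates $G$, this gives $c=0$, a contradiction. ∎

## 6. Proof of Theorem B

Write $gz$ for $\rho(g)(z)$. Since $\rho$ has no global fixed point, every orbit is unbounded in both directions. We first prove the following claim.

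> **Claim.** For all non-empty finite sets $S\subseteq G$ and $Z\subseteq\mathbb R$, there are actions $\rho_+$ and $\rho_-$ without global fixed points, conjugate by a decreasing homeomorphism, such that $\rho_\pm(s)(z)=sz$ for all $s\in S$ and $z\in Z$.

**Step 1: intervals indexed by the line.** Put $Z'=Z\cup SZ$, and let $a=\min Z'$ and $b=\max Z'$. Order $G$ by comparing the points $xb$, and break ties with any fixed left order. This gives a left order for which $x\mapsto xb$ is non-decreasing. Apply Proposition 4.2 to this order and to $S$.

For $z\in\mathbb R$ put
$$\Lambda_z=\bigcup\{x\Lambda:\ x\in G,\ xb\ge z\}.$$
This is a non-empty nested union of convex subspaces, so it is a convex subspace. We have $g\Lambda_z=\Lambda_{gz}$, and $\Lambda_z\supseteq\Lambda_{z'}$ whenever $z\le z'$. For $z\le b$ we have $\Lambda_z\supseteq\Lambda\supseteq c(S)$. Hence
$$s*\Lambda_z=\Lambda_{sz}\qquad(s\in S,\ z\in Z). \tag{5}$$

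Choose $y\in G$ with $yb<a$. Every $x$ with $xb\ge a$ satisfies $x>y$, so $\Lambda_a\subseteq y\Lambda$. By Proposition 4.2(c), there is $g_0\in G$ with
$$\Lambda_a<g_0*\Lambda_a. \tag{6}$$

**Step 2: an ordered set containing both ends of each interval.** Let $\mathcal D$ be the set of downward closed subsets of $V$, ordered by inclusion, with the action induced by $*$.

Let $T=\{\bar z:z\in\mathbb R\}\sqcup\mathbb R$ consist of a reversed copy of the line followed by an ordinary copy. Thus $\bar z<\bar z'$ if and only if $z>z'$, and $\bar z<z'$ for all $z,z'$. Let $G$ act on both copies through $\rho$.

Give $\mathcal D\times T$ the lexicographic order, which the diagonal action preserves. For $z\in\mathbb R$ define
$$\ell(z)=(\Lambda_z^-,\,z),\qquad r(z)=(\Lambda_z^-\cup\Lambda_z,\,\bar z).$$
The map $\ell$ is strictly increasing and $r$ is strictly decreasing. Moreover $\ell(z)<r(z')$ for all $z,z'$, because $0$ belongs to the first coordinate of $r(z')$ and not to that of $\ell(z)$. By (5),
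$$s\,\ell(z)=\ell(sz),\qquad s\,r(z)=r(sz)\qquad(s\in S,\ z\in Z). \tag{7}$$

Put $\xi=\ell(a)$. By (6), $r(a)<g_0\xi$. So the finite set $Y=\ell(Z')\cup r(Z')$ lies in the interval $[\xi,g_0\xi]$.

Let $\Omega=GY$, a countable ordered $G$-set. Every point of $\Omega$ lies in an interval $[g\xi,gg_0\xi]$. The orbit $G\xi$ has more than one point, so it has neither a maximum nor a minimum. Thus every point of $\Omega$ has points of $G\xi$ strictly above it and strictly below it.

**Step 3: realization on the line.** The lexicographic product $\Omega\times\mathbb Q$ is countable, dense and without endpoints, so we may identify it with $\mathbb Q$ as an ordered set. The action of $G$ on the first factor then extends to an action $\alpha:G\to\mathrm{Homeo}_+(\mathbb R)$.

The map $\iota:\Omega\to\mathbb R$ given by $\iota(\eta)=(\eta,0)$ is strictly increasing and equivariant. By Step 2, the $\alpha$-orbit of $\iota(\xi)$ is unbounded in both directions. So $\alpha$ has no global fixed point.

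Since $Z'$ is finite, there are an increasing homeomorphism $h_+$ and a decreasing homeomorphism $h_-$ of $\mathbb R$ such that
$$h_+(\iota(\ell(z)))=z=h_-(\iota(r(z)))\qquad(z\in Z').$$
Put $\rho_\pm=h_\pm\,\alpha\,h_\pm^{-1}$. By (7), these two actions satisfy the Claim.

**Step 4: conclusion.** A basic neighbourhood of $\rho$ is given by a finite set $S\subseteq G$, a compact interval $K$ and a number $\varepsilon>0$. Choose a subdivision $Z=\{z_0<\dots<z_m\}$ of $K$, including its endpoints, with $sz_{j+1}-sz_j<\varepsilon$ for all $s\in S$ and all $j$. Apply the Claim. For $z\in[z_j,z_{j+1}]$, both $\rho_\pm(s)(z)$ and $sz$ lie in $[sz_j,sz_{j+1}]$. So $\rho_+$ and $\rho_-$ lie in the given neighbourhood. This proves the first assertion.

Let $f=h_-h_+^{-1}$, a decreasing homeomorphism with $f\rho_+(g)=\rho_-(g)f$ for all $g$. Suppose there were also a semi-conjugacy $k$ with $k\rho_+(g)=\rho_-(g)k$ for all $g$. The set
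$$\{z\in\mathbb R: k(z)<f(z)\}$$
would be non-empty, bounded above and $\rho_+$-invariant. Its supremum would be a global fixed point of $\rho_+$, which is impossible.

So $\rho_+$ and $\rho_-$ are not semi-conjugate, and at least one of them is not semi-conjugate to $\rho$. Hence $\rho$ is not locally rigid. ∎

## 7. Proofs of the corollaries

**Lemma 7.1.** *Let $\Gamma$ have a presentation with $n$ generators and $m\le n-2$ relators. Let $G$ be the quotient of $\Gamma$ by the intersection of all normal subgroups with left-orderable quotient. Then $G$ is left-orderable and $b_1^{(2)}(G)\ge n-m-1>0$.*

*Proof.* The group $G$ embeds in a product of left-orderable groups, which can be ordered lexicographically.

A cocycle $c:\Gamma\to\mathcal U(G)$ is specified by its values on the $n$ generators, subject to one right $\mathcal U(G)$-linear equation for each relator. By additivity of dimension, these cocycles form a module of dimension at least $n-m$.

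Each such cocycle defines a homomorphism $\Gamma\to\mathcal U(G)\rtimes G$. The target is an extension of $G$ by a torsion-free abelian group, so it is left-orderable. Hence the homomorphism, and with it the cocycle, factors through $G$.

So the cocycles $G\to\mathcal U(G)$ have dimension at least $n-m$. The coboundaries have dimension at most $1$. Now apply (U2). ∎

*Proof of Corollary 1.2.* Let $\Gamma$ and $G$ be as in Lemma 7.1. Since $\mathrm{Homeo}_+(\mathbb R)$ is left-orderable, every action of $\Gamma$ on the line factors through $G$. So the two groups have the same space of actions, and Theorem B applies. ∎

*Proof of Corollary 1.1.* By Theorem A, it suffices to check in each case that $G$ is left-orderable and that $b_1^{(2)}(G)>0$.

Item 2 follows from Lemma 7.1, since here $\Gamma=G$.

For item 1, torsion-free one-relator groups are locally indicable [Br], hence left-orderable [BH]. So item 2 applies.

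For item 3, limit groups are residually free, hence left-orderable. The non-abelian ones have $b_1^{(2)}>0$ by [Pi].

In item 4, the manifold has no spherical boundary component, so its Euler characteristic $\chi$ is negative. It is homotopy equivalent to a finite $2$-complex, so $G$ has a presentation of deficiency $1-\chi\ge2$. In particular $G$ maps onto $\mathbb Z$. For a compact, orientable, irreducible $3$-manifold this implies that $G$ is left-orderable [BRW, Theorem 1.1]. So item 2 applies.

In item 5, amenability gives $b_1^{(2)}(C)=0$. The Mayer–Vietoris estimates in [PT, §3.1] then give $b_1^{(2)}(G)\ge b_1^{(2)}(A)>0$.

For item 6, positivity of $b_1^{(2)}$ is invariant under measure equivalence [Ga]. ∎
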